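\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[text={6.3in,8.6in},centering]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{den}[thm]{Definition}
\newtheorem{oss}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\HH}{\mathbb{H}^N}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[A Widder theory on hyperbolic space]{A Widder theory for the porous medium equation\\ on hyperbolic space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Porous medium equation; hyperbolic space; initial traces; traces at infinity; optimal solvability conditions; uniqueness.}

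\begin{abstract}
We classify the nonnegative solutions of $\partial_t u=\Delta u^m$, $m>1$, on hyperbolic space, with no assumption on their growth. Each solution has an initial trace and a second trace, carried by thin subsets of the sphere at infinity, and the two together determine it. The pairs of traces that occur are characterized by an explicit entropy condition on dyadic trees. This gives hyperbolic counterparts of the Euclidean theorems of Aronson--Caffarelli, B\'enilan--Crandall--Pierre and Dahlberg--Kenig. We also prove that, on an arbitrary noncompact manifold, a measure is an admissible initial datum if and only if a sublinear elliptic inequality with that measure as a source is solvable. On complete manifolds with nonnegative Ricci curvature, we show that the initial datum alone determines a nonnegative solution.
\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a connected noncompact Riemannian manifold of dimension $N\ge2$, and let $m>1$. We study nonnegative solutions of the \emph{porous medium equation}
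\begin{equation}\label{pme}
\partial_t u=\Delta u^m\qquad\text{in } M\times(0,T)\,.
\end{equation}
A \emph{Widder theory}, named after the result \cite{Wid} for the heat equation, is a description of all such solutions by their traces. For $M=\mathbb R^N$ it consists of three classical theorems:
\begin{itemize}
\item every nonnegative solution has a measure $\mu$ as initial trace, and $\mu(B_R)=O(R^{N+2/(m-1)})$ (Aronson and Caffarelli \cite{AC});
\item every measure with this growth is the initial trace of a solution, for some $T>0$ (B\'enilan, Crandall and Pierre \cite{BCP});
\item the initial trace determines the solution (Dahlberg and Kenig \cite{DK}).
\end{itemize}
The aim of this paper is to solve the same three problems on the hyperbolic space $\HH$.

\smallskip

We first recall what is known. Grillo, Muratori and Punzo treated \emph{finite} measures on a class of Cartan--Hadamard manifolds in \cite{GMP1}. In \cite{GMP2} they considered growing data. On $\HH$, they obtain local existence under the \emph{pointwise} bound $|u_0|\le C(1+r)^{1/(m-1)}$, where $r$ is the distance from a pole, and uniqueness among solutions obeying the same bound. They also show that the exponent cannot be increased. For nonnegative Ricci curvature, data integrable against the Green function are studied in \cite{GMoP}. To our knowledge, it was not known whether an arbitrary nonnegative solution on $\HH$ has an initial trace, which measures are admissible, or what information determines a solution.

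The Euclidean answer to the last question cannot hold. Indeed, V\'azquez \cite{Vaz} found the solution
\begin{equation}\label{wave}
u^{m-1}(x,t)=\frac{1}{m(N-1)^2\,t}\,\log^+\!\big(t^{1/(m-1)}P(x,\theta)\big)\,,
\end{equation}
where $P(\cdot,\theta)$ is the Poisson kernel with pole at a point $\theta$ at infinity. Its initial trace is zero, although $\HH$ is stochastically complete.

\smallskip

Our starting point is the work of Grillo, Ishige, Muratori and Punzo \cite{GIMP}, who proved that stochastic incompleteness is equivalent to nonuniqueness of \emph{bounded} solutions of filtration equations. Their idea is to work with a time integral of the nonlinearity, which for \eqref{pme} is
\begin{equation}\label{w}
w(x,t):=\int_0^t u^m(x,s)\,ds\,.
\end{equation}
They prescribe its values on a part of infinity by enclosing it between two elliptic barriers. In the other direction, they derive an elliptic inequality from a weighted time integral and Jensen's inequality. We use both steps, in \eqref{barriers} and in Proposition \ref{jensen} respectively.

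For unbounded solutions on $\HH$, the relevant parts of infinity have harmonic measure zero, and the values of $w$ there are singular measures. The main new difficulty is to identify these parts and to prove that nothing else influences the solution. We do this by decomposing the Green function of an arbitrary Schr\"odinger operator along dyadic trees (Lemma \ref{key}). The same decomposition gives the optimal existence theorem and the uniqueness theorem.

Several other ideas are borrowed. Proving uniqueness through potentials and a time shift goes back to Pierre \cite{Pie}. The factor $1+\eps$ in the proof of Proposition \ref{reduction} adapts a standard device for convex Bellman equations, see \cite{DL}. Our use of Young's inequality is in the spirit of Baras and Pierre \cite{BP}. The form of the solvability condition is modelled on Korenblum's description of zero sets of holomorphic functions by Beurling--Carleson entropy \cite{Kor}, though the entropy needed here is a different one. For boundary traces of semilinear elliptic equations, including exhaustion by solutions with a harmonic majorant and the role of thin sets, see \cite{Dyn,IN}.

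\subsection{Statements of the main results}
Throughout, we set
\[
p:=\frac{m}{m-1}\,,\qquad n:=N-1\,.
\]
A \emph{solution} is a continuous function $u\ge0$ satisfying \eqref{pme} in the sense of distributions. It has \emph{initial datum} $\mu$, a nonnegative Radon measure, if for all $t\in(0,T)$ the function $w(t)$ in \eqref{w} is locally integrable and $\Delta w(t)=u(t)-\mu$. In that case $u(t)\to\mu$ vaguely as $t\to0$. For $\lambda>0$, let $\W_\lambda(\mu)$ be the set of nonnegative $W\in L^1_\loc(M)$ such that
\begin{equation}\label{ell}
-\Delta W+\lambda W^{1/m}\ge\mu\qquad\text{in the sense of distributions in } M\,.
\end{equation}
The first result needs no geometric assumption, not even completeness.

\begin{thm}\label{general}
For a nonnegative Radon measure $\mu$ on $M$, the following are equivalent:
\begin{enumerate}[(a)]
\item for some $T>0$, equation \eqref{pme} has a solution with initial datum $\mu$;
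\item for some $\lambda>0$, the set $\W_\lambda(\mu)$ is not empty.
\end{enumerate}
If $T(\mu)$ is the supremum of such $T$ and $\lambda(\mu)$ is the infimum of such $\lambda$, then
\[
\tfrac1{m-1}\,\lambda(\mu)^{-m}\le T(\mu)\le p^m\,\lambda(\mu)^{-m}\,.
\]
\end{thm}

Now let $M=\HH$, with polar coordinates $x=(r,\theta)$ about a point $o$. We identify the sphere at infinity with the unit sphere $\Sp\subset\mathbb R^N$, whose normalized measure is written $d\theta$ or $|\cdot|$. The Poisson kernel and the Poisson integral of a finite measure $\sigma$ are
\[
P\big((r,\theta'),\theta\big)=\big(e^{-r}+\tfrac12|\theta-\theta'|^2\sinh r\big)^{-n}\,,\qquad P[\sigma]=\int_\Sp P(\cdot,\theta)\,d\sigma(\theta)\,.
\]
Fix nested Borel partitions $\D_0=\{\Sp\},\D_1,\dots$ of $\Sp$ into \emph{cubes}, with $|Q|\asymp2^{-nk}$ and $\operatorname{diam}Q\le C2^{-k}$ for $Q\in\D_k$. For example, one can project radially the dyadic subdivisions of the faces of a Euclidean cube. Put
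\[
r_k:=k\log2\,,\qquad A_k:=\{r_k\le r<r_{k+1}\}\,,\qquad \hat Q:=\{(r,\theta)\in A_k:\ \theta\in Q\}\quad\text{for } Q\in\D_k\,.
\]
The cells $\hat Q$ tile $\HH$ and have volume and diameter of order one. A \emph{tree} is a nonempty family $S$ of cubes that contains all the ancestors of its members. We write
\[
\hat S:=\bigcup_{Q\in S}\hat Q\,,\qquad \partial S:=\bigcap_{k\ge0}\ \bigcup_{Q\in S\cap\D_k}\overline Q\,,\qquad \mu[S]:=\sum_{Q\in S}|Q|\,\mu(\hat Q)\,.
\]

\begin{den}
Positive weights $(\tau_Q)_{Q\in S}$ are \emph{admissible} if their sum over every chain of nested cubes of $S$ is at most $1$. The \emph{entropy} of $S$ is
\[
\E(S):=\inf\Big\{\sum_{Q\in S}|Q|\,\tau_Q^{1-p}:\ \tau\text{ is admissible}\Big\}\in[1,+\infty]\,.
\]
A \emph{thin set} is a set $\partial S$ with $\E(S)<+\infty$. For measures $\mu$ on $\HH$ and $\nu$ on $\Sp$, the \emph{density} $\Theta(\mu,\nu)\in[0,+\infty]$ is the infimum of the numbers $\Theta>0$ for which there is $B\ge0$ such that
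\begin{equation}\label{kor}
\mu[S]+\nu(\partial S)\le B+\Theta\,\E(S)\qquad\text{for all trees } S\,.
\end{equation}
\end{den}

The size of a function at infinity along a tree is measured by
\[
\|v\|_{S,k}:=2^{-nk}\int_{\hat S\cap A_k}|v|\,,\qquad \|v\|_S:=\limsup_{k\to\infty}\|v\|_{S,k}\,.
\]

\begin{den}
A \emph{lateral datum} is a family $(\nu_t)$ of nonnegative, possibly infinite, Borel measures on $\Sp$, each concentrated on a countable union of thin sets, such that $t\mapsto\nu_t(E)$ is nondecreasing and left-continuous for every Borel set $E$. It is the \emph{lateral trace} of a solution $u$ if, for all $t\in(0,T)$ and all trees $S$ of finite entropy,
\[
\nu_t(\partial S)<+\infty\qquad\text{and}\qquad\big\|w(t)-P[\nu_t|_{\partial S}]\big\|_S=0\,.
\]
\end{den}

Here is our main result.

\begin{thm}\label{main}
Let $M=\HH$ and $T\in(0,+\infty)$. There are constants $c,C>0$, depending only on $N$ and $m$, such that the following hold.
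\begin{enumerate}[(i)]
\item Every solution of \eqref{pme} has a unique initial datum $\mu$ and a unique lateral trace $(\nu_t)$. They satisfy
\[
\Theta(\mu,\nu_t)\le C\,T\,(T-t)^{-p}\qquad\text{for all } t\in(0,T)\,.
\]
\item If two solutions $u_1,u_2$ have the same initial datum and $\nu^1_t\le\nu^2_t$ for all $t$, then $w_1\le w_2$. In particular, a solution is determined by its initial datum and its lateral trace.
\item Let $\mu$ be a nonnegative Radon measure and let $(\nu_t)_{0<t\le T}$ be a lateral datum with $\Theta(\mu,\nu_T)<c\,T^{1-p}$. Then \eqref{pme} has a solution with initial datum $\mu$ and lateral trace $(\nu_t)$.
\end{enumerate}
\end{thm}

\begin{cor}\label{coro}
Let $M=\HH$.
\begin{enumerate}[(i)]
\item A measure $\mu$ is the initial datum of a solution if and only if $\mu[S]\le K\E(S)$ for some $K$ and all trees $S$. In that case $T(\mu)\asymp\Theta(\mu,0)^{1-m}$, and infinitely many solutions have this datum.
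\item Taking traces is a bijection from the solutions in $\HH\times(0,+\infty)$ onto the pairs formed by a measure $\mu$ and a lateral datum $(\nu_t)_{t>0}$ with $\Theta(\mu,\nu_t)=0$ for all $t$.
\end{enumerate}
\end{cor}

When the existence time is finite, we determine it only up to multiplicative constants.

\begin{oss}[Computing the entropy]\label{entropy}
For a finite tree, minimizing over one weight at a time gives $\E(S)=e(\Sp)^p$, where
\[
e(Q)=|Q|^{1/p}+\Big(\sum_{Q'\in S\text{ child of }Q}e(Q')^p\Big)^{1/p}.
\]
For any tree, the function $\ell_S:=\sum_{Q\in S}\one_Q$ satisfies
\begin{equation}\label{lorentz}
\int_\Sp\ell_S^p\,d\theta\le\E(S)\le\Big(\sum_{k\ge0}|\{\ell_S>k\}|^{1/p}\Big)^p.
\end{equation}
The first bound is H\"older's inequality along each chain. For the second, take weights proportional to $|\{\ell_S>k\}|^{1/p}$ on $\D_k$. Hence thin sets are Lebesgue null, and compact sets of upper Minkowski dimension less than $n$ are thin.
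\end{oss}

\begin{oss}[Comparison with \cite{BCP} and \cite{GMP2}]
By \eqref{lorentz}, a radial measure is admissible if and only if $\int_{B_R}e^{-nr}d\mu=O(R^p)$. This covers the density $(1+r)^{1/(m-1)}$, and every measure below an admissible one is admissible. In contrast, a measure supported on a ray from $o$ is admissible if and only if $\int e^{-nr}d\mu<+\infty$. So, unlike in $\mathbb R^N$, solvability cannot be read off the function $R\mapsto\mu(B_R)$.

If $w(t)=O(r^p)$ at infinity, then $\nu_t=0$, again by \eqref{lorentz}. The nonnegative solutions of \cite{GMP2} on $\HH$ therefore have zero lateral trace. Integrating \eqref{wave} in time shows that its lateral trace is a constant multiple of $\delta_\theta$.
\end{oss}

The method also extends the Dahlberg--Kenig theorem itself to a large class of manifolds.

\begin{thm}\label{ricci}
Let $M$ be complete, with $\operatorname{Ric}\ge0$. Then two solutions of \eqref{pme} with the same initial datum coincide.
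\end{thm}

\subsection{Notation and basic definitions}
Integrals with no measure indicated are taken with respect to volume, and $B_R=B_R(o)$. Unless stated otherwise, $c$, $C$ and the constants in $\asymp$ depend only on $N$ and $m$.

Let $V\ge0$ be locally bounded. We denote by $G_V^D$ the Dirichlet Green operator of $-\Delta+V$ in a domain $D$, omitting $D$ if $D=\HH$ and $V$ if $V=0$. The words \emph{$V$-harmonic} and \emph{$V$-superharmonic} refer to this operator. We use standard linear potential theory freely. In particular, if $U\ge0$ and $(-\Delta+V)U\ge\alpha\ge0$, then $U\ge G_V\alpha$. Also, a $V$-harmonic function that lies above $-G_V\alpha$, for a locally integrable potential $G_V\alpha$, is nonnegative.

On $\HH$ we have $|\nabla_yG(x,y)|\le CG(x,y)\asymp e^{-nd(x,y)}$ for $d(x,y)\ge1$. Moreover $|\nabla_yP|=nP$, $\int P(y,\theta)\,d\theta=1$, and $G(x,y)/G(x,o)\to P(y,\theta)$ as $x\to\theta$. Since $-\frac1n\log P(\cdot,\theta)$ is a Busemann function,
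\begin{equation}\label{buse}
e^{-nd(x,y)}\le e^{-nr}P(y,\theta)\qquad\text{for } x=(r,\theta)\,.
\end{equation}
Every nonnegative harmonic function is the Poisson integral of a unique measure. We fix a smooth radial probability density $\phi$ supported in $B_{1/2}$ and set $\G:=G\phi$. Then $\G=G(\cdot,o)$ outside $B_{1/2}$ and $\G\asymp2^{-nk}$ on $A_k$, so that $\int\G^{1+1/m}<+\infty$.

We shall also use three known facts.
\begin{enumerate}[(F1)]
\item $G_V\phi\ge\G\exp(-G(V\G)/\G)$, see \cite{GH}. (By the Feynman--Kac formula, $s\mapsto\log G_{sV}\phi(x)$ is convex, so it lies above its tangent at $s=0$.)
\item For a positive classical solution of \eqref{pme} in an open set, the supremum and a H\"older norm on a compact subset are bounded in terms of the $L^m$ norm on a compact neighbourhood of that subset \cite{And,DGV}. These bounds pass to locally uniform limits. We call \emph{regular} the solutions obtained from positive classical ones by taking such limits, possibly repeatedly.
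\item If $Z$ and $f$ are continuous, then $\Delta Z\ge f$ holds in the viscosity sense if and only if it holds in the sense of distributions \cite{Ish}.
\end{enumerate}

Section \ref{aux} states the auxiliary results. The elliptic ones are proved in Section \ref{sec-ell} and the parabolic ones in Section \ref{sec-par}. Section \ref{sec-main} proves the main results and uses only the statements of Section \ref{aux}.

\section{Auxiliary existence and comparison results}\label{aux}

\subsection{Elliptic problems}
In this subsection $M=\HH$.

\begin{lem}\label{poisson}
For every tree $S$ and every finite signed measure $\sigma$ on $\Sp$,
\[
\|P[\sigma]^+\|_S\asymp\sigma^+(\partial S)\,.
\]
\end{lem}

We say that $v\in L^1_\loc(\HH)$ \emph{has a trace on $S$} if $\|v-P[\sigma]\|_S=0$ for some finite signed measure $\sigma$ on $\partial S$, and we then write $\sigma=\tr_Sv$. Lemma \ref{poisson} has the following immediate consequences. The trace is unique, linear and order preserving, and its total variation is comparable to $\|v\|_S$. The class of functions with a trace is closed under limits in $\|\cdot\|_S$. If $S\subset S'$ and $v$ has a trace on $S'$, then $\tr_Sv=(\tr_{S'}v)|_{\partial S}$.

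The next result attaches a Schr\"odinger operator to each tree of finite entropy.

\begin{pro}\label{tree}
Let $\E(S)<+\infty$. There is a locally bounded function $V>0$ such that, with $g:=G_V\phi$, the following hold.
\begin{enumerate}[(i)]
\item $\int gV^{1-p}\le C\E(S)$.
\item If $\alpha\ge0$ is a measure with $\int g\,d\alpha<+\infty$, then $\|G_V\alpha\|_S=0$.
\item If $W\in\W_\lambda(\mu)$, then
\[
\mu[S]+\sup_k\|W\|_{S,k}+\int g\,d\mu+\int gVW\le C\Big(\int\phi W+\lambda^p\,\E(S)\Big).
\]
\item Let $0\le v\in L^1_\loc(\HH)$, and let $\alpha:=(-\Delta+V)v$ be a signed measure with $\int g\,d|\alpha|<+\infty$. Then $v$ has a trace on $S$, and $\|v\|_S\le C\big(\int\phi v-\int g\,d\alpha\big)$.
\end{enumerate}
\end{pro}

The following two propositions are the elliptic cores of uniqueness and of existence.

\begin{pro}\label{liouville}
Let $W\in\W_\lambda(0)$ and $\Lambda>2\lambda$. Let $Z$ be continuous, with $0\le Z\le W$ and $\Delta Z\ge\Lambda Z^{1/m}$. If $\|Z\|_S=0$ for every tree $S$ of finite entropy, then $Z=0$.
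\end{pro}

\begin{pro}\label{super}
Assume \eqref{kor}. Let $S'$ be a tree of finite entropy and $h:=P[\nu|_{\partial S'}]$. There is $C_0=C_0(N,m)$ such that, for $\lambda:=C_0\Theta^{1/p}$, $D:=B_{r_{k+1}}$ and all large $k$, the equation
\begin{equation}\label{dir}
W+\lambda\,G^D(W^{1/m})=h+G^D\mu\qquad\text{in } D
\end{equation}
has a solution $0\le W\in L^1(D)$ with $\int\phi W\le C(B+\Theta+\lambda)$.
\end{pro}

\subsection{Parabolic problems}
In this subsection $M$ is arbitrary. If $u$ has initial datum $\mu$ and $D\Subset M$ is a smooth domain, then $v(t):=w(t)-G^D\mu$ satisfies $\Delta v=u$ and $\partial_tv=(\Delta v)^m$ in $D$. We always take its continuous representative for $t>0$. As $t\downarrow0$, the subharmonic functions $v(t)$ decrease pointwise to $-G^D\mu$.

\begin{lem}\label{comp}
Let $D\Subset M$ be open, and let $v,\bar v$ be continuous on $\overline D\times[t_0,t_1]$. Suppose that their time derivatives and distributional Laplacians are continuous in $D\times(t_0,t_1]$ and satisfy
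\[
\partial_tv\le\big((\Delta v)^+\big)^m\,,\qquad\partial_t\bar v\ge\big((\Delta\bar v)^+\big)^m\,.
\]
If $v\le\bar v$ on the parabolic boundary, then $v\le\bar v$ everywhere.
\end{lem}

\begin{pro}\label{jensen}
Let $u$ be a solution with initial datum $\mu$, and let $0<T'<T$. Then
\[
W:=\int_0^{T'}\big(1-\tfrac t{T'}\big)^p\,u^m(t)\,dt
\]
belongs to $\W_\lambda(\mu)$ for $\lambda=p\,(T')^{-1/m}$. Moreover $w(t)\le(1-t/T')^{-p}\,W$ for $t<T'$.
\end{pro}

\begin{pro}\label{compact}
Let $D_k$ be open sets increasing to $D\subset M$. Let $u_k$ be regular solutions in $D_k\times(0,T)$ with initial data $\mu_k\to\mu$ vaguely in $D$. Suppose that $w_k(t)$ is bounded in $L^1_\loc(D)$ for each $t<T$. Then a subsequence converges locally uniformly to a regular solution $u$ with initial datum $\mu$, and $w_k(t)\to w(t)$ in $L^1_\loc(D)$ for each $t$.
\end{pro}

For $\lambda>0$, put
\[
T_\lambda:=\frac1{(m-1)\lambda^m}\,,\qquad a(t):=\big(1-t/T_\lambda\big)^{-1/(m-1)}\,,
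\]
so that $a'=\lambda^ma^m$ and $a(0)=1$. For a probability density $\zeta\in C_c(0,T)$, we write $f_\zeta:=\int\zeta(t)f(t)\,dt$.

\begin{pro}\label{local}
Let $D\Subset M$ be a smooth domain, $\mu$ a finite nonnegative measure on $D$, and $T<+\infty$. Let $(h_t)_{0<t\le T}$ be a nondecreasing family of nonnegative harmonic functions on $M$. There is a regular solution $u$ in $D\times(0,T)$, with initial datum $\mu$, such that:
\begin{enumerate}[(i)]
\item $w_\zeta-h_\zeta=G^D(\mu-u_\zeta)$ for every $\zeta$;
\item $w(t)\le a(t)W$ for $t<\min(T,T_\lambda)$, whenever $0\le W\in L^1(D)$ satisfies
\begin{equation}\label{vw}
-\int_D(W-h_T)\,\Delta\eta+\lambda\int_DW^{1/m}\eta\ge\int_D\eta\,d\mu
\end{equation}
for all nonnegative $\eta\in C^2(\overline D)$ that vanish on $\partial D$.
\end{enumerate}
Condition \eqref{vw} holds for $W=W^0+h_T$ if $W^0\in\W_\lambda(\mu)$.
\end{pro}

Finally, a failure of comparison produces subsolutions with arbitrarily large absorption.

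\begin{pro}\label{reduction}
Let $u_1,u_2$ be solutions with the same initial datum, and suppose that $w_1\le w_2$ fails. Then there are $\lambda>0$, $W\in\W_\lambda(0)$ and $t_1,\dots,t_J\in(0,T)$ with the following property. For every $\Lambda>0$ there is a continuous $Z\ge0$, $Z\not\equiv0$, such that
\[
\Delta Z\ge\Lambda Z^{1/m}\,,\qquad Z\le W\,,\qquad Z\le\sum_{j=1}^J\big(w_1(t_j)-w_2(t_j)\big)^+\,.
\]
\end{pro}

\section{Proofs for elliptic problems}\label{sec-ell}

We shall repeatedly use Young's inequality in the form
\begin{equation}\label{young}
\lambda W^{1/m}=(VW)^{1/m}\big(\lambda^pV^{1-p}\big)^{1/p}\le\tfrac1m\,VW+\lambda^pV^{1-p}\,.
\end{equation}
It has the following converse. If $W\ge0$, $f>0$ and $V=\frac\lambda2(W+f)^{-1/p}$, then
\begin{equation}\label{reverse}
\lambda W^{1/m}-VW\ge\tfrac\lambda2(W+f)^{1/m}-\lambda f^{1/m}=\big(\tfrac\lambda2\big)^pV^{1-p}-\lambda f^{1/m}\,.
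\end{equation}

\begin{proof}[Proof of Lemma \ref{poisson}]
The function $P[\sigma^+]$ is the least harmonic majorant of $P[\sigma]^+$, so the spherical means of their difference tend to zero. We may therefore assume $\sigma\ge0$. By the mean value property, $\|P(\cdot,\theta)\|_{S,k}\le C$. If $\theta\in\partial S$, this quantity is at least $c$, since $P(\cdot,\theta)\asymp2^{nk}$ on $\hat Q$ when $Q\in\D_k$ and $\theta\in\overline Q$. If $\theta\notin\partial S$, it tends to zero, since the cubes of $S\cap\D_k$ eventually stay at a fixed positive distance from $\theta$. Now integrate with respect to $\sigma$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{tree}]
Choose admissible weights with $\sum|Q|\tau_Q^{1-p}\le2\E(S)$. For $y=(r',\theta')\in A_l$, set
\[
V(y):=\min\big\{\tau_Q\,2^{(l-j)/2}:\ 0\le j\le l,\ Q\in S\cap\D_j,\ \operatorname{dist}(\theta',Q)\le2^{1-j}\big\}\,.
\]
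Then
\[
\int\G V^{1-p}\le C\sum_{Q\in S}|Q|\,\tau_Q^{1-p}\sum_{i\ge0}2^{-i(p-1)/2}\le C\E(S)\,.
\]
Since $g\le\G$, this proves (i).

We next show that $G(V\G)\le C\G$ on $\hat S$. Let $x=(r,\theta)\in\hat Q_K$, where $Q_0\supset\dots\supset Q_K$ and $Q_j\in S\cap\D_j$. For $y=(r',\theta')\in A_l$, let $j=j(y)$ be the largest integer $j\le\min(K,l)$ with $|\theta-\theta'|\le2^{1-j}$. Then $V(y)\le\tau_{Q_j}2^{(l-j)/2}$. The identity
\[
\cosh d(x,y)=\cosh(r-r')+\tfrac12|\theta-\theta'|^2\sinh r\sinh r'
\]
gives $e^{d(x,y)}\ge c\,2^{K+l-2j}$: use the first term if $j=\min(K,l)$, and the second otherwise. In particular $V\le C$ on $B_1(x)$. The set $\{y\in A_l:j(y)=j\}$ has volume at most $C2^{n(l-j)}$. Hence
\[
\frac{G(V\G)(x)}{\G(x)}\le C+C\sum_{j=0}^K\sum_{l\ge j}2^{nK}\,2^{-n(K+l-2j)}\,2^{-nl}\,2^{n(l-j)}\,\tau_{Q_j}2^{(l-j)/2}\le C\,,
\]
because the general term equals $\tau_{Q_j}2^{-(n-1/2)(l-j)}$.

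A radial computation gives $G\one_{A_k}\le C\min(1,e^{-n(r-r_k)})$, so $G(\one_{A_k}\G)\le C\G$. Put $V_k:=V+\one_{A_k}$. By (F1),
\begin{equation}\label{lower}
g\ge G_{V_k}\phi\ge c\,\G\qquad\text{on }\hat S\,,\quad\text{for all } k\,.
\end{equation}
If $U\ge0$ is $V$-superharmonic, then $(-\Delta+V_k)U\ge\one_{A_k}U$, so $U\ge G_{V_k}(\one_{A_k}U)$. Integrating against $\phi$ and using \eqref{lower}, we get
\begin{equation}\label{shell}
\sup_k\|U\|_{S,k}\le C\int\phi U\,.
\end{equation}

\noindent(ii) The potential of $\alpha|_{B_R}$ tends to zero at infinity. So \eqref{shell} gives $\|G_V\alpha\|_S\le C\int_{\HH\setminus B_R}g\,d\alpha$, and we let $R\to\infty$.

\smallskip
\noindent(iii) Let $U:=W+\lambda^pG_V(V^{1-p})$. By (i), $\int\phi U\le\int\phi W+C\lambda^p\E(S)$. By \eqref{young},
\[
(-\Delta+V)U\ge\mu+\tfrac1p\,VW\,.
\]
Hence $\int g\,d\mu+\frac1p\int gVW\le\int\phi U$. The other two terms are bounded by \eqref{lower} and \eqref{shell}.

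\smallskip
\noindent(iv) The function $H:=v-G_V\alpha$ is $V$-harmonic and lies above $-G_V\alpha^+$, so $H\ge0$. By (ii), $\|v-H\|_S=0$, and the estimate follows from \eqref{shell}. It remains to show that $H$ has a trace.

Let $\mathcal M$ be the class of nonnegative $V$-harmonic functions that have a harmonic majorant. Any $H'\in\mathcal M$ is subharmonic. If $P[\sigma]$ is its least harmonic majorant, the spherical means of $P[\sigma]-H'$ tend to zero. So $H'$ has the trace $\sigma|_{\partial S}$.

Choose successively $H_j\in\mathcal M$ with $H_j\le H-\sum_{i<j}H_i$ and with $\int\phi H_j$ at least half of the supremum of the possible values. The series $\sum H_j$ converges in $\|\cdot\|_S$ by \eqref{shell}, so its sum has a trace. Since $\int\phi H_j\to0$, the remainder $H_*:=H-\sum H_j$ dominates no nonzero member of $\mathcal M$.

Suppose that $\|H_*\|_S>0$. Put $f_k:=\one_{\hat S\cap A_k}H_*$. Then $G_{V_k}f_k\le\min(H_*,Gf_k)$, and by \eqref{lower} and \eqref{shell},
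\[
c\,\|H_*\|_{S,k}\le\int\phi\,G_{V_k}f_k\le\int\phi\,Gf_k\le C\int\phi H_*\,.
\]
In $B_{r_k}$, the function $G_{V_k}f_k$ is $V$-harmonic and $Gf_k$ is harmonic. By Harnack's inequality, a subsequence of $G_{V_k}f_k$ converges to a nonzero member of $\mathcal M$ below $H_*$. This is a contradiction. Hence $\|H_*\|_S=0$, and $H$ has a trace.
\end{proof}

The next lemma goes in the opposite direction: it produces trees from a Schr\"odinger operator.

\begin{lem}\label{key}
Let $R\in(1,+\infty]$, and let $V$ be positive a.e.\ and bounded on bounded subsets of $B_R$. Let $g:=G_V^{B_R}\phi$, extended by zero, and $g^\sharp(x):=\sup_{B_1(x)}g$. Assume that $I:=\int_{B_R}gV^{1-p}<+\infty$. Then there are trees $S_0,S_1,\dots$ such that
\begin{equation}\label{decomp}
\sum_i2^{-i}\E(S_i)\le C(1+I)\qquad\text{and}\qquad g^\sharp\le C\,\G\sum_i2^{-i}\one_{\hat S_i}\,.
\end{equation}
If moreover $R=r_{k+1}$, and $\omega$ is the measure on $\partial B_R$ with density $|\nabla g|$, then
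\begin{equation}\label{exit}
\int P(y,\theta)\,d\omega(y)\le C\sum_i2^{-i}\one_{E_i}(\theta)\,,
\end{equation}
where $E_i$ is the set of $\theta$ such that $S_i$ contains every $Q\in\D_k$ with $\theta\in\overline Q$.
\end{lem}

\begin{proof}
We have $\Delta g=\varrho-\phi$ in $\HH$, where $\varrho:=Vg+\omega\ge0$ and $\omega=0$ if $R=+\infty$. Since $\G-g$ is nonnegative and superharmonic,
\begin{equation}\label{riesz}
0\le g\le\G-G\varrho\,.
\end{equation}
For $\theta\in\Sp$, define
\[
s_j(\theta):=\int_{A_j}P(\cdot,\theta)\,g\,,\qquad\pi_j(\theta):=\int_{A_j}P(\cdot,\theta)\,d\varrho\,,\qquad\beta_j:=\min(1,s_1,\dots,s_j)\,,
\]
with $\beta_j:=1$ for $j\le0$. By the formula for $P$, each of $s_j,\pi_j,\beta_j$ varies at most by a factor $C$ on the closure of a cube of $\D_j$.

\smallskip
\noindent\emph{Step 1: two pointwise bounds.} For $j\ge1$, let $\psi_j$ be a radial cut-off equal to $1$ on $B_{r_j}$ and to $0$ outside $B_{r_{j+1}}$, with uniformly bounded gradient and Laplacian. Divide \eqref{riesz} by $\G(x)$ and let $x\to\theta$. Fatou's lemma gives $\int P(\cdot,\theta)\,d\varrho\le1$, and in particular $\varrho(\HH)\le1$. Since $\int\phi P(\cdot,\theta)=1$, it follows that
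\[
\sum_{l>j}\pi_l(\theta)\le1-\int\psi_jP(\cdot,\theta)\,d\varrho=-\int g\,\Delta\big(\psi_jP(\cdot,\theta)\big)\le Cs_j(\theta)\,.
\]
The left-hand side is at most $1$ and is nonincreasing in $j$. Therefore
\begin{equation}\label{tail}
\sum_{l>j}\pi_l\le C\beta_j\qquad\text{for all } j\ge0\,.
\end{equation}

Now let $x=(r,\theta)\in A_l$, $x'\in B_1(x)$ and $1\le j\le l-4$. Then $x'$ is at distance at least $1$ from $B_{r_{j+1}}$. By \eqref{riesz} and \eqref{buse},
\[
g(x')\le\G(x')-\int\psi_jG(x',\cdot)\,d\varrho=-\int g\,\Delta\big(\psi_jG(x',\cdot)\big)\le C\int_{A_j}e^{-nd(x,\cdot)}g\le C\,\G(x)\,s_j(\theta)\,.
\]
Together with $g\le\G$, this gives
\begin{equation}\label{gbeta}
g^\sharp(x)\le C\,\G(x)\,\beta_{l-4}(\theta)\qquad\text{for } x=(r,\theta)\in A_l\,.
\end{equation}

\noindent\emph{Step 2: the trees.} Since $\beta_j$ is nonincreasing in $j$, the family
\[
S_i^\circ:=\bigcup_{j\ge0}\big\{Q\in\D_j:\ \max\nolimits_{\overline Q}\beta_j\ge2^{-i}\big\}
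\]
is a tree. Let $S_i$ consist of its cubes and of their descendants of the next four generations. We have $\beta_j\le\sum_{i\ge0}2^{-i}\one_{\{\beta_j\ge2^{-i}\}}$. So \eqref{gbeta} gives the second inequality in \eqref{decomp}. If $R=r_{k+1}$, the left-hand side of \eqref{exit} is at most $\pi_{k+1}(\theta)\le C\beta_k(\theta)$, and \eqref{exit} follows.

\smallskip
\noindent\emph{Step 3: their entropy.} Adding all children to a tree multiplies its entropy by at most $2^p$. To see this, halve the weight of the root and give every other cube half the old weight of its parent. It is therefore enough to estimate $\E(S_i^\circ)$.

Put $\pi_j':=\min(\pi_j,\beta_j)$. Give the root the weight $1/2$, and for $Q\in S_i^\circ\cap\D_j$ with $j\ge1$ set
\[
\tau_Q:=c_0\,2^{-i/p}\,\min_{\overline Q}\big(\pi_j'\,\beta_j^{-1-1/p}\big)\,.
\]
This is positive, because $s_j>0$ implies $\pi_j>0$. Consider a chain in $S_i^\circ$ ending at $Q\in\D_K$, and pick $\theta\in\overline Q$ with $\beta_K(\theta)\ge2^{-i}$. Let $0\le q\le i$. By \eqref{tail}, the sum of $\pi_j'(\theta)$ over those $j$ with $2^{-q}\le\beta_j(\theta)<2^{1-q}$ is at most $C2^{-q}$. The total weight of the chain is thus at most
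\[
\tfrac12+Cc_0\sum_{q\le i}2^{(q-i)/p}\,.
\]
So the weights are admissible if $c_0=c_0(N,m)$ is small.

On a cube of $S_i^\circ\cap\D_j$ we have $2^{-i}\le C\beta_j$. Summing first over $i$, and integrating only where $\beta_j>0$, we obtain
\begin{align*}
\sum_i2^{-i}\E(S_i^\circ)&\le C+C\sum_{j\ge1}\int(\pi_j')^{1-p}\,\beta_j^{p-1/p}\sum_{i:\,2^{-i}\le C\beta_j}2^{-i/p}\,d\theta\\
&\le C+C\sum_{j\ge1}\int(\pi_j')^{1-p}\beta_j^p\,d\theta\le C+C\sum_{j\ge1}\int\big(s_j+s_j^p\,\pi_j^{1-p}\big)\,d\theta\,.
\end{align*}
By H\"older's inequality, $s_j^p\pi_j^{1-p}\le\int_{A_j}P(\cdot,\theta)\,gV^{1-p}$. The last sum is therefore at most $\int g+I$. Finally, $\int g\le\int gV+\int gV^{1-p}\le1+I$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{liouville}]
Fix $\eps>0$ and let $V:=\frac\Lambda2(Z+\eps\G)^{-1/p}$. Let $H_R$ be the $V$-harmonic function in $B_R$ with boundary values $Z$. By \eqref{reverse} and the maximum principle,
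\begin{equation}\label{ZH}
Z+\big(\tfrac\Lambda2\big)^pG_V^{B_R}(V^{1-p})\le H_R+\Lambda\,\eps^{1/m}\,G(\G^{1/m})\qquad\text{in } B_R\,.
\end{equation}
By \eqref{young}, the function $W+\lambda^pG_V^{B_R}(V^{1-p})$ is $V$-superharmonic in $B_R$. It lies above $Z$, hence above $H_R$. Insert this bound in \eqref{ZH}, integrate against $\phi$ and let $R\to\infty$. Since $\Lambda>2\lambda$, we find that $g:=G_V\phi$ satisfies $\int gV^{1-p}<+\infty$. Let $S_i$ be the trees that Lemma \ref{key} associates with $g$.

For $R>2$, the function $g_R:=G_V^{B_R}\phi\le g$ is subharmonic in $B_R\setminus\overline{B}_{1/2}$ and vanishes on $\partial B_R$. The usual barrier built on an exterior ball of radius $1/4$ gives $|\nabla g_R|\le Cg^\sharp$ on $\partial B_R$. By Green's formula, $\int\phi H_R$ is the surface integral of $Z|\nabla g_R|$ over $\partial B_R$. Hence
\[
\int_{r_k}^{r_{k+1}}\Big(\int\phi H_R\Big)dR\le C\int_{A_k}Zg^\sharp\le C\sum_i2^{-i}\|Z\|_{S_i,k}\,.
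\]
Each term of the series tends to zero as $k\to\infty$, by assumption. By Proposition \ref{tree}(iii), the $i$-th term is at most $C2^{-i}\big(\int\phi W+\lambda^p\E(S_i)\big)$, which is summable by \eqref{decomp}. So the series tends to zero. By Harnack's inequality, $H_R\to0$ locally uniformly along a sequence $R\to\infty$. Now \eqref{ZH} gives $Z\le\Lambda\eps^{1/m}G(\G^{1/m})$, and we let $\eps\to0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{super}]
For a smooth source, \eqref{dir} is solved by minimizing a convex functional, and the solution lies between $0$ and the right-hand side. The case of a measure follows by approximation, because $G^D$ maps bounded sets of measures to precompact sets of $L^1(D)$.

Put $V:=\frac\lambda2(W+\G)^{-1/p}$, which is bounded in $D$. Let $g,\omega,I,S_i,E_i$ be as in Lemma \ref{key}; note that $I<+\infty$ because $W\in L^1(D)$. We have $g=G^D(\phi-Vg)$ and $\int_Dh\,(\phi-Vg)=\int h\,d\omega$. Integrating \eqref{dir} against $\phi-Vg$ and using \eqref{reverse}, we get
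\[
\int\phi W+\big(\tfrac\lambda2\big)^pI\le C\lambda+\int g\,d\mu+\int h\,d\omega\le C\lambda+C\sum_i2^{-i}\big(\mu[S_i]+\nu(E_i\cap\partial S')\big)\,.
\]

Fix admissible weights $\tau'$ on $S'$ with $\sum|Q|(\tau_Q')^{1-p}<+\infty$. Take $k$ so large that the generations after the $k$-th contribute at most $1$ to this sum. Let $S_i'$ be the tree formed by the cubes of $S_i$ of generation at most $k$, together with the cubes of $S'$ that descend from a cube of $S_i\cap\D_k$. Then $E_i\cap\partial S'\subset\partial S_i'$. Halving the weights on both parts shows that $\E(S_i')\le2^{p-1}(\E(S_i)+1)$. By \eqref{kor} and \eqref{decomp},
\[
\int\phi W+\big(\tfrac\lambda2\big)^pI\le C_1\big(\lambda+B+\Theta+\Theta I\big)\,,
\]
with $C_1=C_1(N,m)$. It suffices to take $C_0:=2C_1^{1/p}$.
\end{proof}

\section{Proofs for parabolic problems}\label{sec-par}

\begin{proof}[Proof of Lemma \ref{comp}]
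Suppose that $v-\bar v-\eps(t-t_0)$ has a positive maximum for some $\eps>0$. The maximum point is not on the parabolic boundary, so there $\partial_tv\ge\partial_t\bar v+\eps$. Also $\Delta v\le\Delta\bar v$ at that point, since a strictly subharmonic function has no local maximum. This contradicts the differential inequalities.
\end{proof}

\begin{proof}[Proof of Proposition \ref{jensen}]
Let $\chi(t):=(1-t/T')^p$, so that $-\chi'=\frac p{T'}\chi^{1/m}$. We have $W=-\int_0^{T'}\chi'w\,dt$. By Jensen's inequality,
\[
\Delta W+\mu=-\int_0^{T'}\chi'u\,dt=\frac p{T'}\int_0^{T'}(\chi u^m)^{1/m}\,dt\le p\,\Big(\frac W{T'}\Big)^{1/m}.
\]
The last assertion holds because $\chi$ is decreasing.
\end{proof}

\begin{proof}[Proof of Proposition \ref{compact}]
By (F2), a subsequence converges locally uniformly in $D\times(0,T)$ to a solution $u$. All the other assertions follow once we show that
\begin{equation}\label{noconc}
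\lim_{t\to0}\limsup_{k\to\infty}\int_{B''}w_k(t)=0
\end{equation}
for small concentric balls $B''\Subset B'\Subset B\Subset D$.

Fix $t_1\in(0,T)$ and put $v_k:=w_k-G^B\mu_k$. The functions $v_k(t_1)$ are subharmonic and bounded in $L^1(B)$. So $v_k\le K$ on $\overline{B'}\times(0,t_1]$, with $K$ independent of $k$. Let $\psi$ be smooth, with $\psi>-G^B\mu$ on $\overline{B'}$ and $\psi>K$ on $\partial B'$. Since $G^B\mu_k\to G^B\mu$ in $L^1(B)$, Hartogs' lemma gives $-G^B\mu_k<\psi$ on $\overline{B'}$ for large $k$. For each such $k$, Dini's theorem gives $v_k(t)<\psi$ on $\overline{B'}$ for small $t$. By Lemma \ref{comp},
\[
v_k(t)\le\psi+t\,\|\Delta\psi\|_{L^\infty(B')}^m\qquad\text{in } B'\times(0,t_1]\,.
\]
The left-hand side of \eqref{noconc} is thus at most $\int_{B''}(\psi+G^B\mu)$. This can be made arbitrarily small, because $-G^B\mu$ is integrable and upper semicontinuous.
\end{proof}

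\begin{proof}[Proof of Proposition \ref{local}]
Let $\mathsf H_\eps$ be the Dirichlet heat semigroup of $D$. Set $h_t:=0$ for $t\le0$, and let $h^\eps_t$ be the convolution in time of $h_t$ with a mollifier supported in $(\eps,2\eps)$. Let $u_\eps$ solve the equation in $D\times(0,T)$ with
\[
u_\eps(0)=\mu_\eps:=\eps+\mathsf H_\eps\mu\,,\qquad u_\eps^m=\eps^m+\partial_th_t^\eps\quad\text{on }\partial D\,.
\]
These data are smooth and positive, and they agree at the corner. So $u_\eps$ is a positive classical solution, continuous up to the boundary \cite{LSU}. Integration in time gives
\begin{equation}\label{rep}
w_\eps(t)+G^Du_\eps(t)=h_t^\eps+\eps^mt+G^D\mu_\eps\,.
\end{equation}
Thus $u_\eps$ is bounded in $L^m(D\times(0,T))$. Let $u$ be a limit given by Proposition \ref{compact}. As $m>1$, the convergence also holds in $L^1(D\times(0,T))$. Integrating \eqref{rep} against $\zeta$ and passing to the limit proves (i).

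For (ii), put
\[
W_\eps:=h_T+\mathsf H_\eps(W-h_T)+\eps\,G^D1+\eps^mT\,.
\]
Then $W_\eps\ge\mathsf H_\eps W$, and $W_\eps\to W$ in $L^1(D)$. Take the heat kernel as $\eta$ in \eqref{vw} and apply Jensen's inequality. This gives
\[
-\Delta W_\eps\ge\mu_\eps-\lambda\,\mathsf H_\eps(W^{1/m})\ge\mu_\eps-\lambda W_\eps^{1/m}\,.
\]
Since $a\ge1$, the function $\bar v:=a(t)W_\eps-G^D\mu_\eps$ satisfies $\Delta\bar v\le\lambda aW_\eps^{1/m}$ and $\partial_t\bar v=\lambda^ma^mW_\eps$. It dominates $w_\eps-G^D\mu_\eps$ on the parabolic boundary. Lemma \ref{comp} yields $w_\eps\le aW_\eps$, and we let $\eps\to0$.

For the last assertion, test \eqref{ell} for $W^0$ with $\Phi_j(\eta)$. Here $\Phi_j$ is smooth and convex, vanishes near $0$, and satisfies $0\le\Phi_j'\le1$ and $\Phi_j'\to1$ on $(0,+\infty)$. Use $\Delta\Phi_j(\eta)\ge\Phi_j'(\eta)\Delta\eta$ and $0\le W^0\le W$, and let $j\to\infty$.
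\end{proof}

\begin{proof}[Proof of Proposition \ref{reduction}]
Let $w_1(T')\le w_2(T')$ fail for some $T'<T$. For small $\eps>0$, the function
\[
z(t):=w_1(t)-w_2\big((1+\eps)t+\eps\big)\,,\qquad0<t\le T'\,,
\]
is well defined, and $z^+(T')\not\equiv0$. The functions $z$, $\partial_tz$ and $\Delta z=u_1(t)-u_2((1+\eps)t+\eps)$ are continuous. There is $C_\eps$ such that $\xi^m\le(1+\eps)\xi_0^m+C_\eps((\xi-\xi_0)^+)^m$ for all $\xi,\xi_0\ge0$. Hence
\begin{equation}\label{zsub}
\partial_tz\le C_\eps\big((\Delta z)^+\big)^m\,.
\end{equation}
We have $z(t)\le w_1(t)-w_2(\eps)$, and the right-hand side decreases pointwise to a nonpositive limit as $t\downarrow0$. By Dini's theorem, $z^+$ extends continuously by zero to $t=0$.

By Proposition \ref{jensen}, $z^+\le w_1(T')\le W$ for some $W\in\W_\lambda(0)$; here we use that multiplying a member of $\W_\lambda(0)$ by a positive constant only changes $\lambda$. Next, take a partition $0=t_0<\dots<t_J=T'$ of mesh at most $\eps$. By monotonicity, $z(t)\le w_1(t_j)-w_2(t_j)$ for $t\in(t_{j-1},t_j]$.

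Now divide $[0,T']$ into intervals of a small length $\delta$. Let $[s,s+\delta]$ be the first one on which $z^+$ is not identically zero, so that $z^+(s)=0$. Define
\[
b(t):=\Big(\frac{s+\delta-t}\delta\Big)^{1/(m-1)}\,,\qquad Z:=\max_{s\le t\le s+\delta}b(t)\,z^+(t)\,.
\]
The function $Z$ is continuous and nontrivial, and it obeys the two required upper bounds. If $Z(x_0)>0$, the maximum is attained at an interior time $t_*$, where $\partial_tz=z\,b^{1-m}/((m-1)\delta)$. By \eqref{zsub},
\[
b(t_*)\,\Delta z(x_0,t_*)\ge\Lambda_\delta\,Z(x_0)^{1/m}\,,\qquad\Lambda_\delta:=\big(C_\eps(m-1)\delta\big)^{-1/m}\,.
\]
Also $Z\ge b(t_*)z(\cdot,t_*)$, with equality at $x_0$. So $\Delta Z\ge\Lambda_\delta Z^{1/m}$ holds at $x_0$ in the viscosity sense. It also holds at the zeros of $Z$, which are minimum points. We conclude by (F3), since $\Lambda_\delta\to+\infty$ as $\delta\to0$.
\end{proof}

\section{Proofs of the main results}\label{sec-main}

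\begin{proof}[Proof of Theorem \ref{general}]
\ \smallskip\\
\noindent(a)$\Rightarrow$(b) This follows from Proposition \ref{jensen}, and so does the upper bound for $T(\mu)$.

\smallskip
\noindent(b)$\Rightarrow$(a) Let $W\in\W_\lambda(\mu)$. Apply Proposition \ref{local}, with $h_t=0$ and $T=T_\lambda$, on an exhaustion of $M$ by smooth domains. The resulting solutions satisfy $w_k(t)\le a(t)W$. Proposition \ref{compact} then gives a solution in $M\times(0,T_\lambda)$ with initial datum $\mu$. This also proves the lower bound for $T(\mu)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
\ \smallskip\\
\noindent(i) \emph{The initial datum.} Fix $t_1\in(0,T)$. Let $\rho:=(1+r^2)^{1/2}$ and $D:=\{\rho<L\}$, where $L>2$. For $0<t\le t_1$, put
\[
v(t):=-G^Du(t_1)-\int_t^{t_1}u^m\,ds\,.
\]
Then $\Delta v=u$ and $\partial_tv=(\Delta v)^m$ in $D$, and $v\le0$. A decreasing limit of subharmonic functions is either locally integrable or identically $-\infty$. So $\int_0^{t_1}u^m\,ds$ is either locally integrable or infinite everywhere.

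Suppose that the second case occurs. Then $v(t)\to-\infty$ uniformly on $\overline D$ as $t\downarrow0$. Since $\Delta\rho\le C$, the function $f:=(L-\rho)^p$ satisfies $-\Delta f\le Cf^{1/m}$ in $D$. Hence, for a small $c_1=c_1(N,m)$ and any $\eps>0$, Lemma \ref{comp} applies with $\bar v=-c_1(t+\eps)^{1-p}f$. Letting $\eps\to0$, we get
\[
\int_t^{t_1}u^m(o,s)\,ds\ge c_1\,t^{1-p}(L-1)^p-G^Du(t_1)(o)\,.
\]
The tree of all cubes of generation less than $k$ has entropy $k^p$, by \eqref{lorentz}. Apply Propositions \ref{jensen} and \ref{tree}(iii) to the solution $u(\cdot+t_1)$ and to such a tree with $k\asymp L$. This gives $G^Du(t_1)(o)\le KL^p$, with $K$ independent of $L$. Fixing $t$ with $c_1t^{1-p}>K$ and letting $L\to\infty$ gives a contradiction.

So $w(t_1)\in L^1_\loc(\HH)$. As $t\to0$, the function $u(t)=u(t_1)-\Delta\int_t^{t_1}u^m\,ds$ converges to a nonnegative distribution $\mu$. This is the initial datum.

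\smallskip
\noindent\emph{The trace on one tree.} Let $\E(S)<+\infty$, and let $V,g$ be as in Proposition \ref{tree}. Fix $t\in(0,T)$ and let $W$ be given by Proposition \ref{jensen} with $T'=(T+t)/2$. By Proposition \ref{tree}(iii), the integrals $\int g\,d\mu$ and $\int gVw(t)$ are finite. The same argument for $u(\cdot+t)$ shows that $\int gu(t)$ is finite. Since
\[
(-\Delta+V)w(t)=\mu-u(t)+Vw(t)\,,
\]
Proposition \ref{tree}(iv) shows that $w(t)$ has a trace on $S$. By Proposition \ref{tree}(iii) again,
\begin{equation}\label{nec}
\mu[S]+\big(\tr_Sw(t)\big)(\partial S)\le B+C\,T(T-t)^{-p}\,\E(S)\,,
\end{equation}
with $B$ independent of $S$.

We record a continuity property. Let $\tilde u$ be a solution with the same initial datum, and suppose that $\tilde w(s)\le w(t)$. Proposition \ref{tree}(iv), applied to the difference, gives
\begin{equation}\label{mono}
\|w(t)-\tilde w(s)\|_S\le C\Big(\int\phi\,\big(w(t)-\tilde w(s)\big)+\int g\,u(t)-\int g\,\tilde u(s)\Big).
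\end{equation}
Take $\tilde u=u$, let $s\uparrow t$ and use Fatou's lemma. We find that the nondecreasing map $t\mapsto\tr_Sw(t)$ is left-continuous in total variation.

\smallskip
\noindent\emph{Gluing the traces.} For a countable union of trees with admissible weights, assign to each cube the infimum of its weights in the trees that contain it. If these infima are positive they are admissible, because each finite chain lies in one of the trees. In particular, finite unions of trees of finite entropy have finite entropy. For fixed $t$, the measures $\tr_Sw(t)$ are therefore consistent. They define a number $\sigma(E)$ for each Borel subset $E$ of a thin set.

We claim that any disjoint family of such sets with $\sigma(E)>0$ is countable. Otherwise there are $\eps>0$ and uncountably many disjoint sets $E_\alpha\subset\partial S_\alpha$ with $\sigma(E_\alpha)\ge\eps$. Choose admissible weights $\tau^\alpha$ on $S_\alpha$ such that the vector $y_\alpha:=(|Q|(\tau_Q^\alpha)^{1-p})_Q$, extended by zero outside $S_\alpha$, belongs to $\ell^1$. Since $\ell^1$ is separable, there are distinct indices $\alpha_j$ with $\sum_j\|y_{\alpha_{j+1}}-y_{\alpha_j}\|_{\ell^1}<+\infty$. Then $\sup_jy_{\alpha_j}\in\ell^1$, so the tree $\bigcup_jS_{\alpha_j}$ has finite entropy. The trace on this tree would have infinite mass, which is impossible.

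Take a maximal disjoint family $(E_j)$ of this kind, and set $\nu_t:=\sum_j\sigma|_{E_j}$. By maximality, $\nu_t|_{\partial S}=\tr_Sw(t)$ for every tree $S$ of finite entropy. A measure concentrated on a countable union of thin sets is the supremum of its restrictions to thin sets. Hence $\nu_t$ is unique, and the family $(\nu_t)$ is nondecreasing and left-continuous. The bound on the density is \eqref{nec}.

\medskip
\noindent(ii) Suppose that $w_1\le w_2$ fails. Take $W,\lambda,t_j,Z$ from Proposition \ref{reduction}, with $\Lambda>2\lambda$. If $\E(S)<+\infty$, the ordering of the lateral traces gives $\|(w_1(t_j)-w_2(t_j))^+\|_S=0$ for each $j$. Hence $\|Z\|_S=0$. Proposition \ref{liouville} yields $Z=0$, a contradiction.

\medskip
\noindent(iii) Choose $\Theta<c\,T^{1-p}$ such that \eqref{kor} holds for $(\mu,\nu_T)$, and let $\lambda:=C_0\Theta^{1/p}$. We fix $c$ so small that $T\le T_\lambda$. Take increasing trees $S^j$ of finite entropy such that $\nu_T$ is concentrated on $\bigcup_j\partial S^j$, and put
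\[
\nu_t^j:=\nu_t|_{\partial S^j}\,,\qquad h_t^j:=P[\nu_t^j]\,,\qquad D_k:=B_{r_{k+1}}\,.
\]

For $k$ large depending on $j$, let $W_{j,k}$ be given by Proposition \ref{super} with $h=h_T^j$. The function $1+W_{j,k}$ is a supersolution for $-\Delta+\lambda$, and $\int\phi W_{j,k}$ is bounded. By the weak Harnack inequality, $W_{j,k}$ is bounded in $L^1_\loc$, uniformly in $j$ and $k$. The same holds for the solutions of \eqref{dir} with $h=0$. Their Laplacians are locally bounded as measures, so a subsequence converges in $L^1_\loc$ to some $W^0\in\W_\lambda(\mu)$.

Let $u_{j,k}$ be the solution in $D_k$ that Proposition \ref{local} associates with $\mu|_{D_k}$ and $(h_t^j)$. Both $W_{j,k}$ and $W^j:=W^0+h_T^j$ satisfy \eqref{vw}, so
\[
w_{j,k}(t)\le a(t)\min\big(W_{j,k},W^j\big)\,.
\]
By Proposition \ref{compact}, a subsequence converges as $k\to\infty$ to a solution $u_j$ with initial datum $\mu$. The first bound shows that $w_j(t)$ is bounded in $L^1_\loc$ uniformly in $j$.

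We use the second bound to identify the lateral trace of $u_j$. Fix $\zeta$ and a tree $S$ of finite entropy, and let $V$ be as in Proposition \ref{tree}. By Proposition \ref{local}(i) and the resolvent identity, $y:=(w_{j,k})_\zeta-h_\zeta^j$ satisfies
\[
y=G_V^{D_k}\big(\mu-(u_{j,k})_\zeta+Vy\big)\,.
\]
With $K$ independent of $k$, we have $|y|\le KW^j$ and, by H\"older's inequality, $(u_{j,k})_\zeta\le K(W^j)^{1/m}$. Using \eqref{young} and letting $k\to\infty$, we obtain the two barriers
\begin{equation}\label{barriers}
h_\zeta^j-\Pi\le(w_j)_\zeta\le h_\zeta^j+\Pi\,,\qquad\Pi:=G_V\big(\mu+2KVW^j+KV^{1-p}\big)\,.
\end{equation}
Since $W^j\in\W_\lambda(\mu)$, Proposition \ref{tree}(i)--(iii) gives $\|\Pi\|_S=0$. If $\zeta$ is supported in $(s,t)$, then \eqref{barriers} and monotonicity in time imply
\[
\tr_Sw_j(s)\le\nu_t^j|_{\partial S}\qquad\text{and}\qquad\nu_s^j|_{\partial S}\le\tr_Sw_j(t)\,.
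\]
Letting $s\uparrow t$ shows that $u_j$ has lateral trace $(\nu_t^j)$.

By part (ii), $w_j\le w_{j+1}$. By Proposition \ref{compact}, a subsequence of $u_j$ converges locally uniformly to a solution $u$ with initial datum $\mu$, and $w_j(t)\uparrow w(t)$. Apply \eqref{mono} with $\tilde u=u_j$ and $s=t$. Fatou's lemma gives $\|w(t)-w_j(t)\|_S\to0$. Therefore $\tr_Sw(t)=\lim_j\nu_t^j|_{\partial S}=\nu_t|_{\partial S}$, as required.
\end{proof}

\begin{proof}[Proof of Corollary \ref{coro}]
(i) Letting $t\to0$ in Theorem \ref{main}(i) gives $\Theta(\mu,0)\le CT^{1-p}$. Theorem \ref{main}(iii), with $\nu_t=0$, gives the converse. Since $\E\ge1$, finiteness of $\Theta(\mu,0)$ is equivalent to the stated condition. Points are thin, and $\Theta(\mu,b\,\delta_\theta)=\Theta(\mu,0)$ for all $b\ge0$. So the lateral data $\nu_t=b\,\delta_\theta$ produce infinitely many solutions on a common time interval.

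(ii) Letting $T\to\infty$ in Theorem \ref{main}(i) shows that the traces of a global solution have zero density. Conversely, given such a pair, Theorem \ref{main}(iii) provides a solution on every interval $(0,T)$. By Theorem \ref{main}(ii), these solutions are unique and extend one another.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ricci}]
Suppose that $w_1\le w_2$ fails, and take $W,\lambda,Z$ from Proposition \ref{reduction}. Fix a point $o$ at which the lower semicontinuous representative of $W$ is finite. For $R\ge1$, inequality \eqref{young} with $V=R^{-2}$ shows that $U:=W+\lambda^pR^{2p}$ satisfies $\Delta U\le R^{-2}U$. Hence $e^{R^2\Delta}U\le e\,U$. The Li--Yau lower bound \cite{LY} says that the heat kernel at time $R^2$ with pole $o$ is at least $c/\operatorname{vol}(B_R)$ on $B_R$. Together with the mean value inequality for nonnegative subharmonic functions \cite{LS}, this gives
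\[
\sup_{B_{R/2}}Z\le\frac C{\operatorname{vol}(B_R)}\int_{B_R}Z\le\frac C{\operatorname{vol}(B_R)}\int_{B_R}W\le C\big(W(o)+\lambda^pR^{2p}\big)\,.
\]
So $Z\le K(1+d(\cdot,o))^{2p}$, where $K>0$ does not depend on $\Lambda$.

Choose $x_0$ with $Z(x_0)>0$ and put $d:=d(\cdot,x_0)$. The open set $\Omega:=\{Z>2Kd^{2p}\}$ is nonempty and bounded. By the Laplacian comparison theorem, and since $2p/m=2p-2$,
\[
\Delta\big(Z-2Kd^{2p}\big)\ge\big(\Lambda(2K)^{1/m}-CK\big)\,d^{2p-2}\qquad\text{in }\Omega\,,
\]
in the sense of distributions. For large $\Lambda$, the function $Z-2Kd^{2p}$ is thus positive and subharmonic in $\Omega$ and vanishes on $\partial\Omega$. This is impossible. Hence $w_1\le w_2$, and by symmetry $u_1=u_2$.
\end{proof}

\end{document}
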